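\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\sH}{\mathscr H}
\newcommand{\ve}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp second derivative estimates on Riemannian manifolds]{Sharp second derivative estimates for uniformly elliptic operators on Riemannian manifolds}
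\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $W^{2,\ve}$-estimates for uniformly elliptic equations on manifolds with sectional curvature bounded from below, with right-hand side in $L^n$ and with explicit exponents that do not depend on the curvature. The exponent for supersolutions is optimal in every dimension. The exponent for solutions is strictly larger. It is optimal in dimension three when the ellipticity ratio exceeds $4$, and in every dimension $n\geq3$ when the ratio exceeds an absolute constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the integrability of the Hessian for the equation
\begin{equation}\label{eq-main}
F(D^2u,x)=f\quad\text{in }B_{2R}(x_0)\subset M,
\end{equation}
where $M$ is a complete Riemannian manifold of dimension $n\geq2$, and $F$ is uniformly elliptic with constants $0<\lambda<\Lambda$ and $F(0,\cdot)=0$. We write $K:=\Lambda/\lambda$. Solutions and supersolutions of \eqref{eq-main} belong to the Pucci classes $\cS^*$ and $\overline\cS$ of Definition \ref{def-class}, respectively. The Aleksandrov-Bakelman-Pucci (ABP) method was brought to manifolds by Cabr\'e \cite{Ca}, and extended to negative curvature bounds by Wang and Zhang \cite{WZ}. Assuming $\Sec\geq-\kappa$ and $R\leq R_0$, S.~Kim \cite[Theorem 1.1]{K} used it to prove a $W^{2,\ve}$-estimate for the class $\cS^*$. Her theorem requires $f\in L^{n\eta}$ with $\eta=1+\log_2\cosh(4\sqrt\kappa R_0)$, and gives an unspecified $\ve>0$ that depends on $\sqrt\kappa R_0$.

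In the Euclidean space the estimate is due to Lin \cite{L} and, for fully nonlinear equations, to Caffarelli; see \cite{CC}. The size of $\ve$ has been studied mainly for supersolutions with $f=0$. After work of Armstrong, Silvestre and Smart \cite{ASS} and of Le \cite{Le}, Mooney \cite{Mo} obtained $\ve\geq c(n)K^{1-n}$ and conjectured that this rate is optimal. The best result known to us is that of Nascimento and Teixeira \cite{NT2}, who proved the estimate for viscosity supersolutions with every exponent below the number $\overline\ve$ in \eqref{eq-exponents}. This matches the upper bound $n/((n-1)K+1)$ of \cite{ASS,NT1} when $n=2$, and when $n=3$ and $K\leq4$. For $n\geq3$ and large $K$ it leaves a gap between the orders $K^{1-n}$ and $K^{-1}$. For solutions, the Cordes condition \cite{Co} gives a $W^{2,2}$-estimate when $n=2$, and when $n=3$ and $K<4$. Outside the Cordes range we know of no exponent better than the one for supersolutions, and Le, Sun and Tran \cite[Remark 5.4]{LST} ask for the best one.

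We integrate an ABP inequality over all openings of the touching paraboloids. This idea, and the grouping of eigenvalues by sign, are due to \cite{NT2}. Related integrals of truncated determinants appear in the work of Chen, Trudinger and Wang \cite{CTW} on maximum estimates, and the quasiconvexity of such determinants goes back to \v Sver\'ak \cite{Sv}. We add two things to the method. A semiconcave weight localizes the inequality and makes the curvature a lower order term. For solutions, we add the inequalities for $u$ and $-u$ before examining the eigenvalues; this raises the exponent and allows values up to $2$.

The counterexamples are staircase laminates in the sense of \cite{CFM,AFS}. Stopping a laminate according to the signs of its entries is a device of \cite{CTW}, and matching it with a function that is affine along its splittings follows Burkholder's method; see \cite{BSV}. The new construction for solutions makes the positive and the negative eigenvalues grow in turn, and satisfies both Pucci inequalities at every step.

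To state the results, put for $1\leq j\leq n-1$ and $s\in\R$
\[
c_j:=\frac{K(n-j)}{j},\qquad G_j(s):=(1+c_js)_+^j\,(1-s)_+^{n-j},
\]
and define
\begin{align*}
\Phi_j(p)&:=\int_0^\infty\bigl(G_j(s)-1\bigr)\frac{ds}{s^{1+p}},&&0<p<1,\\
\Phi_j^*(p)&:=\int_0^\infty\bigl(G_j(s)+G_j(-s)-2\bigr)\frac{ds}{s^{1+p}},&&0<p<2.
\end{align*}
Both functions are continuous and tend to $-\infty$ as $p\to0$. Since $G_j'(0)>0$, we have $\Phi_j(p)\to+\infty$ as $p\to1$. Let $\ve_j$ be the first zero of $\Phi_j$. Let $\ve_j^*$ be the first zero of $\Phi_j^*$, or $2$ if there is none. Set
\begin{equation}\label{eq-exponents}
\overline\ve:=\min_j\ve_j,\qquad \ve^*:=\min_j\ve_j^*.
\end{equation}
These numbers depend only on $n$ and $K$. For $s>0$ we have $G_j(-s)\leq e^{-(K-1)(n-j)s}<1$, so $\Phi_j^*<\Phi_j$ on $(0,1)$. Hence $\ve_j^*>\ve_j$ and $\ve^*>\overline\ve$.

\begin{thm}[$W^{2,\ve}$-estimate]\label{thm-main}
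Let $M$ be complete with $\Sec\geq-\kappa$, where $\kappa\geq0$. Let $0<R\leq R_0$, $f\in L^n(B_{2R}(x_0))$, and let $u\in C^2(B_{2R}(x_0))$ be bounded. Assume either
\begin{enumerate}[(a)]
\item $u\in\cS^*(\lambda,\Lambda,f)$ and $0<p<\ve^*$, or
\item $u\in\overline\cS(\lambda,\Lambda,f)$ and $0<p<\overline\ve$.
\end{enumerate}
Then, with $C$ depending only on $n,\lambda,\Lambda,p$ and $\sqrt\kappa R_0$,
\begin{multline}\label{eq-est}
\left(\fint_{B_R(x_0)}|u|^p+|R\D u|^p+|R^2D^2u|^p\right)^{1/p}\\
\leq C\left\{\|u\|_{L^\infty(B_{2R}(x_0))}+\left(\fint_{B_{2R}(x_0)}|R^2f|^n\right)^{1/n}\right\}.
\end{multline}
\end{thm}

We say that \eqref{eq-est} \emph{fails} for a class and an exponent $p$ if, for every $n$-dimensional Riemannian manifold and every point $x_0$ in it, there are radii $R_k\to0$ and smooth functions $u_k$ in that class on $B_{2R_k}(x_0)$, with $f=0$ and $|u_k|\leq1$, such that $\fint_{B_{R_k}(x_0)}|R_k^2D^2u_k|^p\to\infty$.

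\begin{thm}[Optimality]\label{thm-sharp}\leavevmode
\begin{enumerate}[(a)]
\item Suppose that $n=3$ and $K>4$, or that $n\geq3$ and $K\geq K_0:=10^{10}$. Then \eqref{eq-est} fails for $\cS^*$ and every $p\geq\ve^*$.
\item For all $n\geq2$ and $K>1$, \eqref{eq-est} fails for $\overline\cS$ and every $p\geq\overline\ve$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}\leavevmode
\begin{enumerate}[(i)]
\item Fix $n\geq3$. As $K\to\infty$, the optimal exponents for supersolutions and for solutions satisfy
\[
\overline\ve\sim n(n-1)^nK^{1-n},\qquad \ve^*\sim 2n(n-1)^nK^{1-n}.
\]
\item For $n=3$, the estimate \eqref{eq-est} holds for $\cS^*$ with $p=1$ if and only if $K<K_1$, where $K_1\approx5.346$ is the root in $(4,\infty)$ of
\[
K^2-8K-20+8(K-1)\log(K/2)=0.
\]
\end{enumerate}
\end{cor}

Thus Theorem \ref{thm-main} improves the exponent, the hypothesis on $f$ and the class of functions in \cite{K}, and its part (a) goes beyond the exponent of \cite{NT2} already in $\R^n$. Theorem \ref{thm-sharp} closes the gap in \cite{NT2} in all dimensions, proves Mooney's conjecture, and answers the question of \cite{LST} in the stated ranges.

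As in \cite{K}, our estimates are a priori estimates for $C^2$ functions. We have not tried to minimize $K_0$. For other pairs $(n,K)$, Proposition \ref{prop-laminate} shows that $\ve^*$ is optimal whenever $\ve^*<2$ and the minimum in \eqref{eq-exponents} is attained at some $j>n/2$ with $c_j>1$. We make no claim of optimality for solutions in the remaining cases.

\section{Preliminaries}

All manifolds are connected and without boundary. We write $d_y:=d(\cdot,y)$, denote by $|E|$ the volume of a set $E$, and by $\fint_E$ the average over $E$. The Hessian $D^2u(x)$ is regarded as a symmetric endomorphism of $T_xM$ with the Hilbert-Schmidt norm. In Sections 2 and 3, $M$ is complete and $\Sec\geq-\kappa$. The Bishop-Gromov theorem then gives
\begin{equation}\label{eq-doubling}
|B_{2r}(x)|\leq2^n\cosh^{n-1}(2\sqrt\kappa r)\,|B_r(x)|.
\end{equation}
Put $\sH(\tau):=\tau\coth\tau$. We need two standard consequences of the curvature bound.

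\begin{lemma}\label{lem-semiconcave}
Given $x,z\in M$, there is $\xi\in T_xM$ with $|\xi|=d_z(x)$ such that, for all $v\in T_xM$,
\[
d_z^2(\exp_xv)\leq d_z^2(x)+2\langle\xi,v\rangle+H|v|^2,\qquad H:=\sH\bigl(\sqrt\kappa(d_z(x)+|v|)\bigr).
\]
\end{lemma}
\begin{proof}
By \cite[Lemma 3.12]{CMS}, the upper symmetric second derivative of $d_z^2$ along a unit speed geodesic is at most $2\sH(\sqrt\kappa d_z)$. Hence $\tau\mapsto d_z^2(\exp_x\tau v)-H|v|^2\tau^2$ is concave on $[0,1]$. By the first variation formula its right derivative at $0$ is at most $2\langle\xi,v\rangle$, where $-\xi$ is the initial velocity of a minimizing geodesic $[0,1]\to M$ from $x$ to $z$.
\end{proof}

\begin{lemma}\label{lem-jac}
There is $L=L(n,\kappa)\geq\sH(4\sqrt\kappa)$ with the following property. Let $w$ be $C^2$ near $x$, let $d(x,y)\leq1$, and suppose that $w+d_y^2/2$ has a local minimum at $x$. Then $y=\exp_x\D w(x)$ and $|\D w(x)|=d(x,y)$. Moreover, with $\mu:=1+L|\D w(x)|^2$,
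\[
\mu I+D^2w(x)\geq0,\qquad \Jac(\exp\D w)(x)\leq\mu\det\bigl(\mu I+D^2w(x)\bigr).
\]
\end{lemma}
\begin{proof}
The second difference quotients of $d_y^2$ at $x$ are bounded from below, so $x\notin\Cut(y)$ by \cite[Proposition 2.5]{CMS}. The first order condition for a minimum gives the first two claims, and the second order condition gives $D^2(w+d_y^2/2)(x)\geq0$. Cabr\'e's formula \cite[Lemma 3.2]{Ca} states that
\[
\Jac(\exp\D w)(x)=\Jac\exp_x(\D w(x))\cdot\det D^2(w+d_y^2/2)(x).
\]
With $\tau=\sqrt\kappa\,d(x,y)$, the comparison theorems give $D^2(d_y^2/2)(x)\leq\sH(\tau)I$ and $\Jac\exp_x(\D w(x))\leq(\sinh\tau/\tau)^{n-1}$. Both $\sH(\tau)$ and $(\sinh\tau/\tau)^{n-1}$ are at most $1+Ld^2(x,y)$ for a suitable $L$.
\end{proof}

For a symmetric matrix $X$ with eigenvalues $x_1,\dots,x_n$, the Pucci operators are
\[
\cM^-(X):=\lambda\sum x_i^+-\Lambda\sum x_i^-,\qquad \cM^+(X):=-\cM^-(-X),
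\]
where $x^\pm=\max\{\pm x,0\}$. They are Lipschitz, and strictly increasing in each eigenvalue. Put $P(X):=\max x_i^+$ and $N(X):=\max x_i^-$, and introduce the cones
\[
\cC:=\{\cM^-\leq0\}=\Bigl\{\sum x_i^+\leq K\sum x_i^-\Bigr\},\qquad
\cC^*:=\{\cM^-\leq0\leq\cM^+\}=\cC\cap(-\cC).
\]
With $C=C(n,K)$ we have
\begin{equation}\label{eq-cone}
|X|\leq CN(X)\ \text{ on }\cC,\qquad |X|\leq C\min\{N(X),P(X)\}\ \text{ on }\cC^*.
\end{equation}

\begin{definition}\label{def-class}
A $C^2$ function $u$ belongs to $\overline\cS(\lambda,\Lambda,f)$ if $\cM^-(D^2u)\leq f$ a.e. It belongs to $\cS^*(\lambda,\Lambda,f)$ if $\cM^-(D^2u)\leq|f|$ and $\cM^+(D^2u)\geq-|f|$ a.e.
\end{definition}

\section{Uniform $W^{2,\ve}$-estimate for elliptic operators}

Write $B_r:=B_r(x_0)$. After rescaling the metric, and multiplying $u$ and $f$ by a positive constant, we may assume throughout this section that
\begin{equation}\label{eq-normal}
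R=1,\qquad \|u\|_{L^\infty(B_2)}\leq\frac1{100},\qquad\fint_{B_2}|f|^n\leq1.
\end{equation}
We now use $\kappa$ for the rescaled bound $\kappa R_0^2$. Constants $C$ depend only on $n,\lambda,\Lambda,p$ and $\kappa$.

\subsection{ABP type estimate}
Let $\Omega:=\{d_{x_0}\leq7/4\}$, a compact subset of $B_2$.

\begin{definition}[Contact set]
For $t\geq1$, let $\cG_t(u)$ be the set of $x\in\Omega$ for which there is $y$ with $d(x,y)\leq1/5$ such that $u+\frac t2d_y^2$ attains its minimum over $B_2$ at $x$.
\end{definition}

\begin{lemma}\label{lem-contact}
There is a bounded lower semicontinuous function $a:\Omega\to[1,\infty)$ such that $\cG_t(u)=\{a\leq t\}$ for every $t\geq1$. On $\Omega$,
\begin{equation}\label{eq-contact}
|\D u|^2\leq a,\qquad D^2u\geq-(a+L)I.
\end{equation}
\end{lemma}
\begin{proof}
The set of pairs $(x,t)$ with $x\in\cG_t(u)$ is closed, by compactness of the set of possible vertices $y$.

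The contact sets increase with $t$. Indeed, let $x\in\cG_t(u)$ have vertex $y$, let $t'>t$, and put $\tau=t/t'$ and $d=d(x,y)$. Choose $y'$ on a minimizing geodesic from $x$ to $y$ with $d(x,y')=\tau d$. Then
\[
d_y^2\leq\bigl(d_{y'}+(1-\tau)d\bigr)^2\leq\tau^{-1}d_{y'}^2+(1-\tau)d^2,
\]
with equality at $x$. Hence $x\in\cG_{t'}(u)$ with vertex $y'$.

Next, $\cG_t(u)=\Omega$ for large $t$. Choose $r\in(0,1/10)$ so that, for all $y$ within distance $r$ of $\Omega$, the ball $B_r(y)$ is convex and $d_y^2$ is smooth with $D^2d_y^2\geq I$ on it. For $x\in\Omega$ put $y=\exp_x(\D u(x)/t)$. If $t$ is large, uniformly in $x$, then $x\in B_r(y)$, and $u+\frac t2d_y^2$ is convex on $B_r(y)$ with a critical point at $x$. Outside $B_r(y)$ this function exceeds its value at $y$. So $x\in\cG_t(u)$.

Thus $a(x):=\min\{t\geq1:x\in\cG_t(u)\}$ has the first properties claimed. If $x\in\cG_t(u)$ has vertex $y$, then $y\in B_2$, and so $\frac t2d^2(x,y)\leq u(y)-u(x)\leq1/50$. Lemma \ref{lem-jac} for $w=u/t$ gives $|\D u(x)|^2=t^2d^2(x,y)\leq t$ and $D^2u(x)\geq-(t+L)I$. Take $t=a(x)$.
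\end{proof}

Let $b$ be the function given by Lemma \ref{lem-contact} for $-u$. Define
\[
\rho:=\dist(\cdot,M\setminus B_{3/2}),
\]
or $\rho\equiv1$ if $M=B_{3/2}$. Then $0\leq\rho\leq3$ on $M$, $\rho\geq1/2$ on $B_1$, and $\rho=0$ outside $B_{3/2}$. Apply Lemma \ref{lem-semiconcave} with $z$ a nearest point to $x$ in $M\setminus B_{3/2}$. We obtain $\xi=\xi(x)$ with $|\xi|\leq\rho(x)$ such that
\begin{equation}\label{eq-weight}
\rho^2(\exp_xv)\leq\rho^2(x)+2\langle\xi,v\rangle+L|v|^2\qquad\text{for }|v|\leq1.
\end{equation}
If $\rho\equiv1$, take $\xi=0$. Wherever $\rho^2$ is differentiable we have $2\xi=\D\rho^2$, so $\xi$ is measurable. At each point of $\Omega$ define a polynomial in $s$ by
\begin{multline*}
Q(s):=\bigl(\rho^2+2s\langle\xi,\D u\rangle+Ls^2|\D u|^2\bigr)^2\\
\times\bigl(1+Ls^2|\D u|^2\bigr)\det\bigl((1+Ls^2|\D u|^2)I+sD^2u\bigr).
\end{multline*}
Note that $Q(0)=\rho^4$, and that replacing $u$ by $-u$ turns $Q(s)$ into $Q(-s)$.

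\begin{lemma}[Weighted ABP estimate]\label{lem-abp}
For every $t\geq1$,
\[
\int_\Omega\bigl(\one_{\{t\geq a\}}Q(1/t)-\rho^4\bigr)\geq0,\qquad
\int_\Omega\bigl(\one_{\{t\geq b\}}Q(-1/t)-\rho^4\bigr)\geq0.
\]
\end{lemma}
\begin{proof}
Let $y\in B_{3/2}$. By \eqref{eq-normal}, the function $u+\frac t2d_y^2$ exceeds its value at $y$ wherever $d_y>1/5$. Its minimum over $B_2$ is therefore attained at a point of $\cG_t(u)$ within distance $1/5$ of $y$. By Lemma \ref{lem-jac}, the $C^1$ map $\phi_t:=\exp(\D u/t)$ sends that point to $y$. Hence $B_{3/2}\subset\phi_t(\cG_t(u))$, and the area formula gives
\[
\int_\Omega\rho^4\leq\int_{\cG_t(u)}(\rho^4\circ\phi_t)\,\Jac\phi_t\leq\int_{\cG_t(u)}Q(1/t).
\]
The last step uses Lemma \ref{lem-jac} and the square of \eqref{eq-weight}. The second inequality is the first one for $-u$.
\end{proof}

\subsection{Integration over the openings}
For a symmetric matrix $X$ put
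\[
\Pi(X,s):=\prod_{i=1}^n(1+sx_i)_+ ,
\]
and define
\begin{align*}
U_p(X)&:=\int_0^\infty\bigl(\Pi(X,s)-1\bigr)\frac{ds}{s^{1+p}},&&X\in\cC,\ 0<p<1,\\
U_p^*(X)&:=\int_0^\infty\bigl(\Pi(X,s)+\Pi(X,-s)-2\bigr)\frac{ds}{s^{1+p}},&&X\in\cC^*,\ 0<p<2.
\end{align*}
By \eqref{eq-cone}, the expressions in parentheses are bounded by $C\min\{1,s|X|\}$ and $C\min\{1,s^2|X|^2\}$, respectively. So $U_p$ and $U_p^*$ are continuous in $(X,p)$ and positively homogeneous of degree $p$ in $X$, and $U_p^*$ is even. Let $Z_j$ be the diagonal matrix with $j$ entries $c_j$ and $n-j$ entries $-1$. Then $\cM^-(Z_j)=0$, $\Pi(Z_j,s)=G_j(s)$, and
\[
U_p(Z_j)=\Phi_j(p),\qquad U_p^*(Z_j)=\Phi_j^*(p).
\]

\begin{lemma}\label{lem-sign}
If $p<\ve^*$, then $U_p^*<0$ on $\cC^*\setminus\{0\}$. If $p<\overline\ve$, then $U_p<0$ on $\cC\setminus\{0\}$.
\end{lemma}
\begin{proof}
Suppose first that $X\neq0$ and $\cM^-(X)=0$. Then $X$ has $j$ positive eigenvalues for some $1\leq j\leq n-1$. Replace these by their mean, and replace the others by their mean $-r<0$. The result is $rZ_j$. By the arithmetic-geometric mean inequality, $\Pi(X,s)\leq\Pi(rZ_j,s)$ for every real $s$. Hence $U_p^*(X)\leq r^p\Phi_j^*(p)<0$ in the first case, and $U_p(X)\leq r^p\Phi_j(p)<0$ in the second.

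Any $X\in\cC\setminus\{0\}$ has a negative eigenvalue. Increase another eigenvalue until $\cM^-=0$. This does not decrease $U_p$, which proves the second assertion.

Any $X\in\cC^*\setminus\{0\}$ has at least two nonzero eigenvalues. Let $x_1$ vary and keep the others fixed. The matrix stays in $\cC^*$ for $x_1$ in a compact interval, with $\cM^-=0$ at the upper end and $\cM^+=0$ at the lower end. Neither end is the zero matrix. By the first paragraph and evenness, $U_p^*<0$ at both ends. Since $U_p^*$ is convex in $x_1$, we get $U_p^*(X)<0$.
\end{proof}

\begin{lemma}\label{lem-coercive}
There is $\delta=\delta(n,K,p)>0$ such that the following hold.
\begin{enumerate}[(a)]
\item If $p<\ve^*$, $X\in\cC^*$, $a\geq N(X)$ and $b\geq P(X)$, then
\[
\int_0^\infty\Bigl[\one_{\{t\geq a\}}\det\bigl(I+\tfrac Xt\bigr)+\one_{\{t\geq b\}}\det\bigl(I-\tfrac Xt\bigr)-2\Bigr]t^{p-1}dt\leq-\delta\max\{a,b\}^p.
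\]
\item If $p<\overline\ve$, $X\in\cC$ and $a\geq N(X)$, then
\[
\int_0^\infty\Bigl[\one_{\{t\geq a\}}\det\bigl(I+\tfrac Xt\bigr)-1\Bigr]t^{p-1}dt\leq-\delta a^p.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), homogeneity lets us assume $\max\{a,b\}=1$. The admissible triples $(X,a,b)$ then form a compact set. On this set the bracket is bounded by $C\min\{1,t^{-2}\}$, so the integral is continuous by dominated convergence. Where their indicators are nonzero, the two determinants equal $\Pi(X,\pm1/t)$. Thus the integral is at most $U_p^*(X)$, which is negative for $X\neq0$. For $X=0$ it equals $-(a^p+b^p)/p<0$. Compactness gives (a). The proof of (b) is the same, with the bound $C\min\{1,t^{-1}\}$.
\end{proof}

\subsection{Proof of the $W^{2,\ve}$-estimate}
In case (a) of Theorem \ref{thm-main}, put $\theta:=\min\{a,b\}$, $\Theta:=\max\{a,b\}$ and
\[
J:=\int_1^\infty\bigl[\one_{\{t\geq a\}}Q(1/t)+\one_{\{t\geq b\}}Q(-1/t)-2\rho^4\bigr]t^{p-1}dt.
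\]
In case (b), put $\theta=\Theta:=a$ and
\[
J:=\int_1^\infty\bigl[\one_{\{t\geq a\}}Q(1/t)-\rho^4\bigr]t^{p-1}dt.
\]
The functions $a$, $b$ and the coefficients of $Q$ are bounded on $\Omega$. So the brackets are $O(t^{-2})$ and $O(t^{-1})$, respectively, uniformly on $\Omega$. Since $p<2$ in case (a) and $p<1$ in case (b), Fubini's theorem applies, and Lemma \ref{lem-abp} gives
\begin{equation}\label{eq-J}
\int_\Omega J\geq0.
\end{equation}

\begin{prop}\label{prop-pointwise}
Let $g:=1+|f|$. In both cases, almost everywhere in $\Omega$,
\[
J\leq-\frac\delta2\rho^4\Theta^p+Cg^n\qquad\text{and}\qquad|D^2u|\leq C(\Theta+g).
\]
\end{prop}
\begin{proof}
Fix a point at which the Pucci inequalities hold.

(i) We first replace $D^2u$ by a matrix in the cone. In case (a), its eigenvalues lie in $[-a-L,b+L]$ by \eqref{eq-contact}. Truncate them to $[-a,b]$. The new matrix satisfies $\cM^-\leq Cg$ and $\cM^+\geq-Cg$. If $\cM^->0$, multiply its positive eigenvalues by the factor in $[0,1)$ that makes $\cM^-=0$. If instead $\cM^+<0$, shrink the negative eigenvalues in the same way until $\cM^+=0$. Either operation changes the matrix by at most $Cg$. We obtain $X\in\cC^*$ with $N(X)\leq a$ and $P(X)\leq b$. In case (b), truncate from below at $-a$ and, if necessary, shrink the positive eigenvalues, to obtain $X\in\cC$ with $N(X)\leq a$. In both cases, by \eqref{eq-cone} and \eqref{eq-contact},
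\begin{equation}\label{eq-X}
|D^2u-X|\leq Cg,\qquad|X|\leq C\theta,\qquad|\D u|^2\leq\theta.
\end{equation}
This proves the bound on $|D^2u|$.

(ii) Next we estimate the coefficients of
\[
Q(s)-\rho^4\det(I+sX)=:\sum_{k=1}^{2n+6}e_ks^k.
\]
Put $\gamma:=g/\theta$ and $\omega:=\sum_{l=1}^4\rho^{4-l}\theta^{-l/2}$. By \eqref{eq-X},
\[
Q(\sigma/\theta)=(\rho^2+2\alpha_1\sigma+\alpha_2\sigma^2)^2\,(1+\alpha_2\sigma^2)\det\bigl(I+\sigma X/\theta+\sigma Y+\alpha_2\sigma^2I\bigr),
\]
where
\[
|\alpha_1|\leq\rho\theta^{-1/2},\qquad0\leq\alpha_2\leq L/\theta\leq L\min\{1,\gamma\},\qquad|Y|\leq C\gamma.
\]
As a polynomial in $\sigma$, the first factor differs from $\rho^4$ by coefficients of size at most $C\omega$. The product of the other two differs from $\det(I+\sigma X/\theta)$ by coefficients of size at most $C(\gamma+\gamma^n)$. Since $\rho$, $\omega$ and $|X|/\theta$ are at most $C$,
\[
|e_k|\theta^{-k}\leq C(\omega+\rho^4\gamma+\gamma^n).
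\]
Set
\[
\Xi:=\rho^4\Theta^p,\qquad\mathcal R:=\sum_{l=1}^4\Xi^{1-l/4}+g\,\Xi^{1/2}+g^n.
\]
Because $p<2\leq n$, we have $p-l/2\leq p(1-l/4)$, $p-1\leq p/2$ and $p-n\leq0$. Since $1\leq\theta\leq\Theta$, it follows that
\begin{equation}\label{eq-ek}
|e_k|\theta^{p-k}\leq C\mathcal R\qquad\text{for all }k\geq1.
\end{equation}
We also have $e_1=4\rho^2\langle\xi,\D u\rangle+\rho^4\tr(D^2u-X)$, so $|e_1|\leq C(\rho^3\theta^{1/2}+\rho^4g)$. Hence
\begin{equation}\label{eq-e1}
|e_1|\int_\theta^\Theta t^{p-2}dt\leq C\rho^3\int_1^\Theta t^{\frac{3p}4-1}dt+C\rho^4g\int_1^\Theta t^{\frac p2-1}dt\leq C\mathcal R.
\end{equation}

(iii) In case (a), the contributions of $e_1$ to $J$ cancel for $t\geq\Theta$. The interval $0<t<1$ contributes $-2/p$ to the integral in Lemma \ref{lem-coercive}(a). That lemma, \eqref{eq-ek} and \eqref{eq-e1} therefore give
\[
J\leq\rho^4\Bigl(-\delta\Theta^p+\frac2p\Bigr)+|e_1|\int_\theta^\Theta t^{p-2}dt+2\sum_{k\geq2}\frac{|e_k|\theta^{p-k}}{k-p}\leq-\delta\,\Xi+C\mathcal R.
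\]
In case (b), Lemma \ref{lem-coercive}(b) and \eqref{eq-ek} give
\[
J\leq\rho^4\Bigl(-\delta\Theta^p+\frac1p\Bigr)+\sum_{k\geq1}\frac{|e_k|\theta^{p-k}}{k-p}\leq-\delta\,\Xi+C\mathcal R.
\]
Finally, Young's inequality and $1\leq g^2\leq g^n$ yield $C\mathcal R\leq\frac\delta2\Xi+C'g^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \eqref{eq-J}, Proposition \ref{prop-pointwise}, \eqref{eq-normal} and \eqref{eq-doubling},
\[
\int_{B_1}\Theta^p\leq16\int_\Omega\rho^4\Theta^p\leq C\int_{B_2}g^n\leq C|B_1|.
\]
Since $|\D u|\leq\Theta$, $|D^2u|\leq C(\Theta+g)$ and $g^p\leq g^n$, the left side of \eqref{eq-est} is at most $C$. Undoing the normalization completes the proof.
\end{proof}

\section{Optimality of the exponents}

\subsection{Laminate technique}
A \emph{splitting} replaces one diagonal entry $x$ of a diagonal matrix by one of two numbers $x'<x<x''$, with the probabilities that preserve the mean. By a \emph{laminate} we mean the random matrix $Y$ obtained from an initial matrix $X_0$ by a finite tree of splittings. It is \emph{contained in} a set if all matrices of the tree belong to that set. Let $\cO$ be the open cone $\{\cM^-<0<\cM^+\}$ for the class $\cS^*$, and the open cone $\{\cM^-<0\}$ for the class $\overline\cS$. The next lemma uses the standard realization of laminates by Hessians; see \cite{MS,CFM}.

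\begin{lemma}\label{lem-realize}
Suppose that a family of laminates contained in $\cO$ has a common initial matrix $X_0$ and satisfies $\sup\E|Y|^{p_0}=\infty$. Then \eqref{eq-est} fails for the corresponding class and every $p\geq p_0$.
\end{lemma}
\begin{proof}
Let $w$ be smooth, with $D^2w=X$ on a bounded open set $E\subset\R^n$. Suppose that the $l$th entry $x$ of $X$ is split into $x'$ and $x''$. Choose a smooth $1$-periodic function $\psi$ with $x'\leq x+\psi''\leq x''$, such that $x+\psi''$ equals $x'$ and $x''$ on open subsets of a period whose lengths are arbitrarily close to the two probabilities. Choose $\chi\in C_c^\infty(E)$ with $0\leq\chi\leq1$, equal to $1$ on an open set of nearly full measure in $E$.

Adding $k^{-2}\chi(z)\psi(kz_l)$ changes $w$ by $O(k^{-2})$. It changes $D^2w$ by $\chi(z)\psi''(kz_l)$ in the $l$th diagonal entry, up to an error $O(k^{-1})$. The segment between the two new matrices lies in $\cO$, because $\cM^\pm$ are monotone. So for large $k$ the new Hessian stays in $\cO$, and it equals each of the two new matrices on an open subset of $E$ of nearly the prescribed proportion.

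Start from $\frac12\langle X_0z,z\rangle$, with $E$ the unit ball, and follow the tree. We obtain $w\in C^\infty(\R^n)$ such that
\[
D^2w\in\cO,\qquad\sup_{|z|\leq2}|w|\leq2|X_0|+1,\qquad\fint_{|z|<1}|D^2w|^{p_0}\geq\tfrac12\E|Y|^{p_0}.
\]
On a given manifold, define $u_R(\exp_{x_0}Rz):=w(z)$ for $|z|<2$. As $R\to0$, the rescaled metrics converge smoothly to the Euclidean one, and $R^2D^2u_R$ converges uniformly to $D^2w$. The values of $D^2w$ on $\{|z|\leq2\}$ form a compact subset of $\cO$. Hence, for small $R$, the function $u_R$ belongs to the class with $f=0$, and $\fint_{B_R(x_0)}|R^2D^2u_R|^{p_0}\geq\frac14\E|Y|^{p_0}$. Dividing by $2|X_0|+1$ proves the claim for $p_0$. H\"older's inequality gives it for $p>p_0$.
\end{proof}

\subsection{Construction of the laminates}
If $X$ has eigenvalues of both signs, the integral defining $U_p^*(X)$ converges even when $X\notin\cC^*$. Termwise integration gives
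\begin{equation}\label{eq-explicit}
U_p^*(X)=\sum_{k=0}^n\sigma_k(X)\frac{N^{p-k}+(-1)^kP^{p-k}}{k-p}.
\end{equation}
Here $N=N(X)$, $P=P(X)$, and $\sigma_k$ are the elementary symmetric functions of the eigenvalues. For $p=1$ the term $k=1$ is $\sigma_1(X)\log(P/N)$.

\begin{prop}\label{prop-laminate}
Let $1\leq j\leq n-1$.
\begin{enumerate}[(a)]
\item If $j>n/2$, $c_j>1$ and $\Phi_j^*(p_0)=0$ for some $p_0\in(0,2)$, then \eqref{eq-est} fails for $\cS^*$ and every $p\geq p_0$.
\item If $\Phi_j(p_0)=0$ for some $p_0\in(0,1)$, then \eqref{eq-est} fails for $\overline\cS$ and every $p\geq p_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $c:=c_j$. Let $V_p:=U_p^*$ in case (a) and $V_p:=U_p$ in case (b), so that $V_{p_0}(Z_j)=0$.

(i) \emph{The initial matrix.} We choose $X_0$ with $V_{p_0}(X_0)\neq0$. In case (b), take $X_0=-I$. In case (a), consider the diagonal matrix with $j$ entries $r>0$ and $n-j$ entries $-1$. By \eqref{eq-explicit}, its value of $U^*_{p_0}$ is real analytic in $r$. Since $j\geq2>p_0$, this value is asymptotic to
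\[
r^j\int_0^1s^{j-p_0-1}(1-s)^{n-j}ds\qquad\text{as }r\to\infty.
\]
It is therefore nonzero for some $r_0\in(1,c)$. Let $X_0$ be the corresponding matrix.

(ii) \emph{The splittings.} Let $h>0$ be small and $q:=1+h$. For the current diagonal matrix $X$, write $P=P(X)$ and $N=N(X)$, and let $i$ be the number of positive entries.

In case (a) we assume $\max\{r_0,q\}\leq cq^{-2}$ and use two moves. An \emph{upward move} splits a smallest positive entry $x$ into $qx$ and $-N$. A \emph{downward move} splits a negative entry $x$ of smallest modulus into $qx$ and $P$. The rules are these.
\begin{itemize}
\item If $i=j$, finish when $P/N>cq^{-3}$, and otherwise move upward.
\item If $i=n-j$, finish when $N/P>cq^{-3}$, and otherwise move downward.
\item If $n-j<i<j$, move upward when $P\leq N$, and downward when $P>N$.
\end{itemize}
An upward move is made only when $i>n-j\geq1$, so there are at least two positive entries. It leaves $N$ unchanged. It either keeps $i$ and multiplies $P$ by $1$ or $q$, or keeps $P$ and lowers $i$ by one. The downward move is symmetric. By induction, all entries have modulus at least $1$ and belong to $\{-N,-N/q,P/q,P\}$, and
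\[
n-j\leq i\leq j,\qquad\max\{P/N,N/P\}\leq cq^{-2}.
\]

In case (b), put $\beta:=cq^{-2}N$ and use the following rules.
\begin{itemize}
\item If $i<j$, split a negative entry $x$ of smallest modulus into $qx$ and $\beta$.
\item If $i=j$ and some positive entry is less than $\beta$, split it into $\beta$ and $-N$.
\item If $i=j$ and all positive entries equal $\beta$, finish.
\end{itemize}
The first rule is used only when there are at least two negative entries, so $N$ never decreases. By induction, $i\leq j$, the positive entries are at most $\beta$, and the other entries belong to $\{-N,-N/q\}$ and have modulus at least $1$.

In both cases the entries $x_l$ satisfy
\[
\sum x_l^+\leq jcq^{-2}N<K(n-j)N/q\leq K\sum x_l^-,
\]
and in case (a) the same holds for $-X$. So every matrix produced lies in $\cO$. When the process finishes, we have, up to a permutation of the entries,
\begin{equation}\label{eq-finish}
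X=r\bigl(\pm Z_j+O(h)\bigr),\qquad1\leq r\leq|X|,
\end{equation}
where the minus sign occurs only in case (a).

Call a move a \emph{growth move} if it splits $x$ into $qx$ and a number of the opposite sign. All moves are of this kind except those of the second rule in case (b), and at most $j$ of the latter occur consecutively.

(iii) \emph{The effect of one move.} Fix $0<p<p_0$. From now on $C$ is independent of $h$ and of the parameter $T$ introduced below. Consider a move from $X$ to $\widetilde X$ that replaces $x$ by the random number $\tilde x$. The entries that are not moved include $-N$, and in case (a) they also include $P$. Write $\Pi(X,s)=(1+sx)_+\Pi_0(s)$, where $\Pi_0$ is the product over these entries.

In case (a), $\Pi_0$ vanishes outside $(-1/P,1/N)$. In case (b) only $s>0$ is relevant, and $\Pi_0$ vanishes for $s\geq1/N$. On the remaining range of $s$ we have $\Pi_0\leq C$ and $1+sx>0$. On that range we also have $1+s\tilde x\geq0$, except in a growth move when $\tilde x=qx$ and $1/q<-sx<1$, and then $1+s\tilde x\geq-h$. Since $\E\tilde x=x$, a growth move satisfies
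\[
0\leq\E\Pi(\widetilde X,s)-\Pi(X,s)\leq Ch\,\one_{\{1/q<-sx<1\}}.
\]
Integration against $|s|^{-1-p}ds$ gives
\begin{equation}\label{eq-loss}
0\leq\E V_p(\widetilde X)-V_p(X)\leq Ch^2|X|^p.
\end{equation}
For the other moves, $\E V_p(\widetilde X)=V_p(X)$. Moreover, $\E|\widetilde X|^2-|X|^2$ is the variance of $\tilde x$. It is always nonnegative, and in a growth move it is at least $hx^2\geq h$.

(iv) \emph{Conclusion.} Given $T>|X_0|$, run the process until it finishes, or $|X|>T$, or $m$ moves have been made. This defines a laminate $Y$ contained in $\cO$, all of whose matrices satisfy $|X|\leq CT$. If $\nu$ is the number of growth moves, then
\[
h\,\E\nu\leq\E|Y|^2\leq CT^2.
\]
The total number of moves is at most $(j+1)(\nu+1)$. By Markov's inequality we may choose $m=m(h,T)$ so that the probability of making $m$ moves is at most $h$. Summing \eqref{eq-loss}, we find
\[
|\E V_p(Y)-V_p(X_0)|\leq Ch^2T^p\,\E\nu\leq ChT^{p+2}.
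\]

Suppose that $\E|Y|^{p_0}\leq A<\infty$ for all small $h$ and all $T$. We bound $\E|V_p(Y)|$ according to the way the process ends.
\begin{itemize}
\item By \eqref{eq-finish} and the continuity of $V_p$, the finished branches contribute at most $A(|V_p(Z_j)|+o(1))$ as $h\to0$.
\item The branches with $|Y|>T$ contribute at most $CAT^{p-p_0}$.
\item The branches with $m$ moves contribute at most $ChT^p$.
\end{itemize}
Letting $h\to0$ and then $T\to\infty$ gives
\[
|V_p(X_0)|\leq A\,|V_p(Z_j)|\qquad\text{for all }0<p<p_0.
\]
As $p\uparrow p_0$ this forces $V_{p_0}(X_0)=0$, contrary to (i). Hence $\sup\E|Y|^{p_0}=\infty$, and Lemma \ref{lem-realize} applies.
\end{proof}

\subsection{Proof of optimality}
It remains to locate the index at which $\ve^*$ is attained.

\begin{lemma}\label{lem-three}
Let $n=3$ and $K>4$. Then $\Phi_2^*$ has exactly one zero in $(0,2)$ and is positive beyond it. This zero is $\ve^*$.
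\end{lemma}
\begin{proof}
Put $c=c_2=K/2>2$. The function $G_2(s)+G_2(-s)-2$ equals $2c(c-2)s^2>0$ on $(0,1/c]$. In particular $\Phi_2^*(p)\to+\infty$ as $p\to2$. For $s\geq1/c$ the function equals $G_2(s)-2$. Since $G_2$ is log-concave, there is exactly one change of sign, at some $s_1>0$. Consequently $s_1^p\Phi_2^*(p)$ is strictly increasing in $p$, which proves the first claim.

Now let
\[
H(s):=G_2(2s)-G_1(s)=(1+Ks)_+^2(1-2s)_+-(1+2Ks)_+(1-s)_+^2.
\]
On $[-\frac1{2K},\frac12]$ we have $H(s)=(K+1)s^2(K-1-2Ks)$. To the left of this interval $H\geq0$, with $H=0$ for $s\leq-1/K$. To the right of it $H\leq0$. Put $s_0:=\frac{K-1}{2K}>\frac1K$. Then $H\geq0$ on $[-s_0,s_0]$ and $H\leq0$ elsewhere, so
\[
2^p\Phi_2^*(p)-\Phi_1^*(p)=\int_\R\frac{H(s)}{|s|^{1+p}}ds\geq s_0^{-p}\int_\R\frac{H(s)}{|s|}ds.
\]
Let $\ell:=\int_{1/2}^1(1-s)^2ds/s$. The intervals $[-\frac1K,-\frac1{2K}]$, $[-\frac1{2K},0]$, $[0,\frac12]$ and $[\frac12,1]$ contribute to the last integral, respectively,
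\[
\ell+\frac1{12K},\qquad\frac{(K+1)(3K-1)}{24K^2},\qquad\frac{(K+1)(K-3)}{24},\qquad-\ell-\frac K{12}.
\]
The sum is $\frac1{24}(K^2-4K+4K^{-1}-K^{-2})>0$. Thus $\Phi_1^*<0$ wherever $\Phi_2^*\leq0$, and so $\ve_1^*\geq\ve_2^*$.
\end{proof}

\begin{lemma}\label{lem-large}
Let $n\geq3$ and $K\geq10^{10}$. Then $\ve^*<1$, and every $j$ with $\ve_j^*=\ve^*$ satisfies $j>n/2$ and $c_j>1$.
\end{lemma}
\begin{proof}
Put $A:=(3K)^{n/2}$ and $p_1:=1/(2A)$. If $j\leq n/2$, then
\[
(1+c_j)^j\leq(Kn/j)^j\leq K^{n/2}e^{n/e}\leq A.
\]
If $c_j\leq1$, then $(1+c_j)^j\leq2^n\leq A$. In either case, the convexity of $(1+c_js)^j$ gives $G_j(s)\leq1+As$ on $[0,1]$. Hence
\[
\Phi_j^*(p)<\Phi_j(p)\leq\frac A{1-p}-\frac1p<0\qquad\text{for }p\leq p_1,
\]
and $\ve_j^*>p_1$.

Now take $j=\lceil2n/3\rceil\leq n-1$, for which $c_j\geq K/4$. By Bernoulli's inequality, $G_j(\pm s)\geq1-\min\{1,Kns\}$ for all $s>0$. On $[\frac12,\frac34]$ we have
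\[
G_j(s)\geq(K/8)^{2n/3}4^{-n/3}=(K/16)^{2n/3}.
\]
Since $Kn\leq A$, we have $(Kn)^{p_1}\leq2$. Therefore
\[
\Phi_j^*(p_1)\geq\frac14\Bigl(\frac K{16}\Bigr)^{2n/3}-\frac{2(Kn)^{p_1}}{p_1(1-p_1)}\geq\frac14\Bigl(\frac K{16}\Bigr)^{2n/3}-16A.
\]
This is positive, because $64\leq4^n$ and $(K/16)^{2/3}>4\sqrt{3K}$ for $K\geq10^{10}$. Hence $\ve^*<p_1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
For (b), apply Proposition \ref{prop-laminate}(b) to an index $j$ with $\ve_j=\overline\ve$. For (a), Lemma \ref{lem-three} or Lemma \ref{lem-large} provides an index $j>n/2$ with $c_j>1$ and $\ve_j^*=\ve^*<2$. Apply Proposition \ref{prop-laminate}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The following estimates are uniform for $0<p\leq1/2$ as $K\to\infty$. We have $\Phi_j(p)=-1/p+O(K^j)$, so $\ve_j^*>\ve_j\geq c(n)K^{-j}$. For $j=n-1$ and $c=K/(n-1)$,
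\begin{align*}
\Phi_{n-1}(p)&=-\frac1p+c^{n-1}\int_0^1s^{n-2-p}(1-s)\,ds+O(K^{n-2}),\\
\Phi_{n-1}^*(p)&=\Phi_{n-1}(p)-c^p\Bigl(\frac1p+O(1)\Bigr).
\end{align*}
The second line follows from the substitution $s\mapsto s/c$ in the term containing $G_{n-1}(-s)$. Set $p=\tau K^{1-n}$. Then, locally uniformly for $\tau>0$,
\[
K^{1-n}\Phi_{n-1}(p)\to\frac1{n(n-1)^n}-\frac1\tau,\qquad
K^{1-n}\Phi^*_{n-1}(p)\to\frac1{n(n-1)^n}-\frac2\tau.
\]
So $\ve_{n-1}$ and $\ve_{n-1}^*$ have the stated asymptotics, and they realize the minima in \eqref{eq-exponents} for large $K$. Optimality follows from Theorems \ref{thm-main} and \ref{thm-sharp}.

(ii) Let $K>4$. By Theorems \ref{thm-main} and \ref{thm-sharp} and Lemma \ref{lem-three}, the estimate holds with $p=1$ exactly when $\Phi_2^*(1)<0$. Formula \eqref{eq-explicit} gives
\[
8\Phi_2^*(1)=K^2-8K-20+8(K-1)\log(K/2).
\]
The right side is negative at $K=4$ and increases to $+\infty$ on $[4,\infty)$. This settles the range $K>4$. If $K\leq4$, the class $\cS^*(\lambda,\Lambda,f)$ is contained in $\cS^*(\lambda,5\lambda,f)$, for which the estimate holds.
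\end{proof}

\end{document}
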